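\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newenvironment{claimproof}{\noindent{\em Proof of claim:} }{\hfill$\diamond$\par\smallskip}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\newcommand{\wmin}[1]{\textnormal{\textsc{Weighted MinCSP}}\ensuremath{(#1)}}
\newcommand{\FPT}{\textnormal{\textsf{FPT}}}
\newcommand{\Wone}{\textnormal{\textsf{W}[1]}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\on}{\mathsf{on}}
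\newcommand{\off}{\mathsf{off}}

\title{Almost Satisfiable Constraints over Finite Domains:\\
A Dichotomy for Weighted MinCSP with Equality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \textsc{Weighted MinCSP} we seek a cheapest set of at most $k$ constraints whose removal makes a given instance satisfiable. Its parameterized complexity has been classified on the Boolean domain. For larger finite domains there are results on particular families, such as linear equations. We prove a dichotomy for every finite constraint language that contains equality, over every finite domain. The problem is fixed-parameter tractable in $k$ if the core of the language has a majority polymorphism and satisfies an explicit condition on its $5$-ary polymorphisms. Otherwise it is W[1]-hard. The algorithm is deterministic. It rests on a theorem about walks in majority instances, which turns every language with a majority polymorphism into a directed cut problem with no loss in cost. We solve this cut problem by a variant of flow augmentation and a Ramsey argument that finds irrelevant constraints.
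\end{abstract}

\tableofcontents

\section{Introduction}

A system of constraints that has no solution may still be a few errors away from having one. Finding these errors is the \textsc{MinCSP} problem. Over finite domains, we know which constraint languages allow satisfiability to be decided in polynomial time~\cite{bulatov,zhuk}, and which allow the number of violated constraints to be minimized in polynomial time~\cite{kkr}. The second class is small, and it is natural to take the number $k$ of errors as a parameter. \textsc{Bipartization}~\cite{rsv}, \textsc{Multiway Cut}~\cite{marx} and \textsc{Almost 2-SAT}~\cite{ro} are all fixed-parameter tractable problems of this kind.

Kim, Kratsch, Pilipczuk and Wahlstr\"om~\cite{fa3} classified all Boolean languages, with and without weights, using flow augmentation~\cite{fa1}. Dabrowski, Jonsson, Ordyniak, Osipov and Wahlstr\"om~\cite{lin} studied linear equations. They showed that two-variable equations are tractable over effective Euclidean domains and hard over rings such as $\Z_6$, and they left $\Z_4$ open. They later described the work on rings as a step towards a classification over all finite domains~\cite{rings}, and recently settled $\Z_{p^d}$~\cite{modular}. Dichotomies are also known for some infinite-domain families~\cite{ow,opw}. In this paper we classify the weighted problem over all finite domains, assuming only that the language contains the constraint $x=y$.

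\medskip\noindent\textbf{Background.}
A \emph{constraint language} $\Gamma$ is a finite set of relations on a finite set $D$. An instance is a set of constraints $R(x_1,\dots,x_r)$ with $R\in\Gamma$. We use the weighted problem of~\cite{fa3}, which has separate budgets for cardinality and weight.

\begin{center}
\fbox{\begin{minipage}{0.95\textwidth}
\wmin{\Gamma}\\[4pt]
\begin{tabular}{l p{0.74\textwidth}}
\textsc{Instance}: & An instance $I$ over $\Gamma$, weights $\omega\colon I\to\mathbb N^+$, and integers $k$ and $W$.\\
\textsc{Parameter}: & $k$.\\
\textsc{Question}: & Is there $Z\subseteq I$ with $|Z|\le k$ and $\omega(Z)\le W$ such that $I-Z$ is satisfiable?
\end{tabular}
\end{minipage}}
\end{center}

A \emph{polymorphism} of $\Gamma$ is an operation on $D$ that preserves every relation of $\Gamma$ when applied coordinatewise. A ternary operation $m$ is a \emph{majority} if $m(a,a,b)=m(a,b,a)=m(b,a,a)=a$ for all $a,b$. The \emph{core} of $\Gamma$ is its restriction to a smallest image of a unary polymorphism. Passing to the core does not change which sets of constraints are satisfiable.

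\medskip\noindent\textbf{Results.}
Picture the first four arguments of a $5$-ary operation as the quadrants of a square: upper left, upper right, lower left and lower right. We call $f$ a \emph{row selector} if it satisfies the first identity below, and a \emph{column selector} if it satisfies the second:
\[
f(a,a,b,b,c)=c,\qquad f(a,b,a,b,c)=c\qquad\text{for all }a,b\in D\text{ and }c\in\{a,b\}.
\]

\begin{definition}
A language $\Gamma$ is \emph{selective} if for every $R\in\Gamma$, all $\bt_1,\dots,\bt_4\in R$ and every tuple $\bv$ of the same length, some polymorphism $f$ of $\Gamma$ is a row selector or a column selector and satisfies $f(\bt_1,\bt_2,\bt_3,\bt_4,\bv)\in R$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a finite constraint language over a finite domain that contains equality. If the core of $\Gamma$ has a majority polymorphism and is selective, then \wmin{\Gamma} is in \FPT. Otherwise it is \Wone-hard, even with polynomially bounded weights.
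\end{theorem}

Both conditions can be checked by a finite search. They play the roles that bijunctivity and $2K_2$-freeness play in the Boolean dichotomy~\cite{fa3}. Informally, selectivity says that deleting one constraint cannot serve two independent cuts. The algorithm also applies to all sublanguages and to the unweighted problem.

\begin{example}
Let $\Gamma$ consist of all relations $ax+by=c$ over $\Z_{p^e}$, and let $d$ be the $p$-adic ultrametric. Put $m(x,y,z)=y$ if $d(y,z)<d(x,y)$, and $m(x,y,z)=x$ otherwise. Put $f(x_1,\dots,x_4,z)=x_1$ if $d(x_1,x_2)$ or $d(x_3,x_4)$ equals the diameter of $\{x_1,\dots,x_4\}$, and $f(x_1,\dots,x_4,z)=m(x_1,x_3,z)$ otherwise. Then $m$ is a majority and $f$ is a row selector. An affine map preserves the comparison of two distances unless it sends both to zero. Hence $m$ and $f$ commute with affine maps and are polymorphisms.

Let $(x_i,y_i)$, $i\le4$, be solutions of $ax+by=c$. The diameter of the four points $ax_i=c-by_i$ is attained in a row or a column. On these points, $f$ or its transpose ignores its last argument, so it yields a solution for every $\bv$. Thus $\Gamma$ is selective, and Theorem~\ref{thm:main} gives a weighted version of the algorithm of~\cite{modular}.
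\end{example}

\medskip\noindent\textbf{Walks.}
In a satisfiable 2-CNF formula, every conflict between prescribed values is explained by a path of implications. Over larger domains this is false. In $\Z_4$, a path can force a variable into $\{1,3\}$ while an odd cycle of equations $x=-y$ excludes both values. The balanced subgraph methods of~\cite{lin,modular} deal with such cycles using the group structure of the ring. A general majority language has no such structure, and its obstructions are only known to have bounded pathwidth~\cite{dk}.

We order the variables and give each the list of values that extend to all later variables, in the spirit of directional consistency~\cite{dp}. We prove that walks through these lists explain every conflict, \emph{even after one arbitrary value is added to each list}. We then find an order in which every cheap assignment leaves only a bounded number of lists. The added values can therefore be guessed, and the problem becomes a directed cut problem in which each constraint owns a bundle of arcs.

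\medskip\noindent\textbf{Rails and grids.}
Next we arrange the candidate arcs in a bounded number of sequences, called rails, from each of which one arc is to be cut. Arcs with a common owner induce matchings between the rails. If these matchings contain no large grid, dynamic programming finishes the task. If one does, we find an irrelevant constraint in it. This combination of flow augmentation, irrelevant vertices and grid-free matchings is due to Hatzel et al.~\cite{hatzel}, and Jonsson et al.~\cite{jlvw} applied related ideas to Boolean \textsc{MinCSP}. Our contribution at this step is to show that a solution deep inside a grid would contradict selectivity.

\medskip\noindent\textbf{Roadmap.}
Section~\ref{sec:walks} proves the walk theorem and Section~\ref{sec:rails} constructs the rails. The algorithm is in Section~\ref{sec:algorithm} and the lower bound is in Section~\ref{sec:hardness}. Section~\ref{sec:conclusions} discusses what remains open.

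\medskip\noindent\textbf{Preliminaries and notation.}
From now on $\Gamma$ is a fixed core with equality, and $r$ is its maximum arity. A quantity is \emph{bounded} if it is at most a computable function of $k$. A relation is \emph{invariant} if it is preserved by all idempotent polymorphisms of $\Gamma$. We use two standard facts; see~\cite{bkw}. First, every nonempty invariant relation can be defined from $\Gamma$ and constants by conjunction and existential quantification. Second, a relation preserved by a majority contains every tuple whose projections to at most two coordinates lie in the corresponding projections of the relation~\cite{bp}.

For a binary relation $\rho$ we write $\dom\rho$, $\ran\rho$ and $\rho^{-1}$ for its domain, range and inverse, and $\rho(F)$ for the image of a set $F$. Relations are composed from left to right. We let $\Delta_A=\{(a,a):a\in A\}$. In a digraph, $\delta(X)$ is the set of arcs leaving $X$.

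\begin{proposition}[Important cuts, {\cite{marx}, \cite[Chapter 8]{book}}]\label{prop:important}
Given a digraph, a root, a node set $T$ and an integer $K$, one can compute in fpt time at most $4^K$ sets of at most $K$ arcs, each separating the root from $T$, with the following property. For every set $Y$ of at most $K$ arcs separating the root from $T$, one of the computed sets leaves reachable all nodes that $Y$ leaves reachable.
\end{proposition}

The next statement is the anti-isolation lemma; see~\cite{pw}.

\begin{lemma}\label{lem:anti}
Let $x_1,\dots,x_h$ be nodes of a rooted digraph. Suppose that for each $i$, some set of at most $K$ arcs separates the root from all $x_j$ with $j\ne i$, but not from $x_i$. Then $h\le(K+1)4^{K+1}$.
\end{lemma}
\begin{proof}
Add a node $t$ and all arcs $x_it$. Apply Proposition~\ref{prop:important} to $\{t\}$ and $K+1$. For each $i$, some computed set leaves $x_i$ reachable and hence contains $x_it$.
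\end{proof}

A \emph{subgrid} of an array is obtained by choosing some rows and some columns. The \emph{product Ramsey theorem}~\cite{grs} says that for all $a,b,c,g$ there is a computable $g'$ such that every $c$-colouring of the $a\times b$ subgrids of a $g'\times g'$ array is constant within some $g\times g$ subgrid.

\section{Walks in Majority Instances}\label{sec:walks}

In this section $m$ is any majority operation on $D$. A subset of $D^n$ is \emph{closed} if it is preserved by $m$, and $\langle S\rangle$ is the smallest closed set containing $S$.

\subsection{Convex Sets and Tight Maps}

A subset $F$ of a closed set $M$ is \emph{convex in $M$} if $m(x,y,z)\in F$ whenever $x,y,z\in M$ and at least two of them lie in $F$. These are the absorbing sets of~\cite{bk} for the operation $m$. Singletons are convex, and so are intersections of convex sets.

\begin{lemma}\label{lem:convex}
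Let $M$ be a closed set and $\rho$ a closed binary relation.
\begin{enumerate}[(1)]
\item (Helly property.) Nonempty convex subsets of $M$ that intersect pairwise have a common element.
\item If $F$ is convex in $\dom\rho$, then $\rho(F)$ is convex in $\ran\rho$.
\item If $\dom\rho=\ran\rho=M$ and the convex sets $F_j\subseteq M$ have a common element, then $\rho(\bigcap_jF_j)=\bigcap_j\rho(F_j)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), given at least three sets, choose by induction $x_j$ in all but the $j$th for $j=1,2,3$, and take $m(x_1,x_2,x_3)$. Part (2) follows from the definition. For (3), if $y$ lies in every $\rho(F_j)$, apply (1) to the sets $F_j$ and $\rho^{-1}(y)$.
\end{proof}

Let $F_0,F_1\subseteq D$. Consider an expression built with $m$ from one variable and from constants, each designated as a member of $F_0$ or of $F_1$. The map it defines is \emph{tight for $(F_0,F_1)$} if the expression becomes the identity on $\{0,1\}$ when $m$ is read as Boolean majority and each constant from $F_j$ is read as $j$. For example, $m(a_0,a_1,\cdot)$ is tight for $a_j\in F_j$, with the arguments in any order.

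Tight maps are closed under composition. They preserve every closed binary relation containing $\Delta_{F_0\cup F_1}$. Moreover, if $F$ is convex in a closed set containing $F_0\cup F_1$, and $F_j\subseteq F$ for some $j$, then they preserve $F$. Indeed, if the variable takes a value in $F$ and is read as $j$, every subexpression with Boolean value $j$ has its value in $F$.

We say that $b$ is \emph{between} $p$ and $q$ if for every map $h$ that is tight for $(\{p\},\{q\})$ there is another such map $h'$ with $h'(h(b))=b$. The next proof uses polynomials with smallest image, a device from tame congruence theory~\cite{hm}.

\begin{lemma}\label{lem:between}
The following statements hold.
\begin{enumerate}[(1)]
\item Let $F_0,F_1$ be nonempty convex subsets of a closed set $L\subseteq D$, and let $c\in D$. There are $p\in F_0$, $q\in F_1$ and a tight map $h$ such that $h(F_0)=\{p\}$, $h(F_1)=\{q\}$, and $h(c)$ is between $p$ and $q$.
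\item If $b$ is between $p$ and $q$, there is a term $\tau$ in $m$ with $\tau(b,p,q)=b$ such that $\tau(x,y,z)\in F$ whenever $F$ is convex in $M$, $x\in M$ and $y,z\in F$. In particular, $\tau(x,y,y)=y$.
\item Let $b$ be between $p$ and $q$. Let $\rho$ be closed, with $(p,p),(q,q)\in\rho$ and $b\in\dom\rho\cap\ran\rho$. If both $\rho$ and $\rho^{-1}$ meet $\{p,b\}\times\{b,q\}$, then $(b,b)\in\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Choose a tight $h$ minimizing $|h(F_0)|+|h(F_1)|$. Suppose that $a\ne a'$ lie in $h(F_0)\subseteq F_0$, and fix $d\in F_1$. Let $\theta(x,y)$ be the result of applying $m(x,d,\cdot)$ to $y$ exactly $|D|!$ times, and put $a''=\theta(a,a')\in F_0$. Then $\theta(x,x)=x$ and $\theta(a,a'')=a''$. The maps $\theta(a,\cdot)$ and $\theta(\cdot,a'')$ are tight. Applied in this order, they send both $a$ and $a'$ to $a''$, contradicting minimality. So $h(F_0)=\{p\}$, and likewise $h(F_1)=\{q\}$. Finally, follow $h$ by a map tight for $(\{p\},\{q\})$ such that the image of $c$ has the smallest possible orbit under these maps.

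(2) Choose a tight $h'$ with $h'(m(p,q,b))=b$. In the expression $h'(m(p,q,x))$, replace the constants $p,q$ by variables $y,z$.

(3) Fix $(b,y),(y',b)\in\rho$. If $(p,q)\in\rho$, then applying $\tau$ to $(y',b),(p,p),(p,q)$ gives $(p,b)$. So $\rho$ contains $(p,b)$ or $(b,q)$. Symmetrically, it contains $(b,p)$ or $(q,b)$. If it contains $(p,b)$ and $(q,b)$, apply $\tau$ to $(b,y),(p,b),(q,b)$. The case of $(b,p)$ and $(b,q)$ is symmetric.

Suppose that $(p,b),(b,p)\in\rho$; the case of $(b,q),(q,b)$ is the same. Let $\Omega$ be the orbit of $b$ under tight maps. For all $c,c'\in\Omega$, the relation $\rho$ contains $(p,c)$ and $(c',p)$. Applying $m$ to $(q,q)$ and these two pairs gives $(g_1(c'),g_2(c))\in\rho$, where $g_1=m(q,p,\cdot)$ and $g_2=m(q,\cdot,p)$. Choose a tight $h$ minimizing $|h(\Omega)|$. Then $hg_1(\Omega)=h(\Omega)=hg_2(\Omega)$, so $(d,d)\in\rho$ for some $d\in\Omega$. Some tight map sends $d$ to $b$.
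\end{proof}

\subsection{The Walk Theorem}

A \emph{binary instance} $J$ consists of closed unary constraints and closed binary constraints on distinct variables. We require that both projections of each binary constraint occur among the unary constraints. Let $D_v$ be the intersection of the unary constraints on $v$. Fix an order $v_1,\dots,v_n$ of the variables. Let $J_i$ be the instance induced by $v_i,\dots,v_n$, and let $S_i$ be its set of solutions. Define
\[
L_{v_i}(J)=\{\varphi(v_i):\varphi\in S_i\}.
\]

A \emph{pin} is a pair $(v,a)$ requiring that $v$ take the value $a$. A \emph{walk} is a nonempty sequence of variables with a binary constraint between each two consecutive ones. Given lists $\Lambda_v$, a \emph{realization} of a walk gives each visit to a variable $v$ a value in $\Lambda_v$, so that the constraints of the walk hold. Different visits to one variable may receive different values. Let $R_\pi$ be the set of pairs formed by the first and last value of a realization of $\pi$.

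\begin{theorem}[Walk theorem]\label{thm:walk}
Let $J$ be a satisfiable binary instance. For each variable $v$ choose any $\eta_v\in D_v$, and put $\Lambda_v=L_v(J)\cup\{\eta_v\}$. If no solution of $J$ respects a set $\Pi$ of pins, then there are $(u,a),(v,b)\in\Pi$, possibly equal, and a walk $\pi$ from $u$ to $v$ with $(a,b)\notin R_\pi$.
\end{theorem}

\begin{proof}
A \emph{port} of $J_i$ is a pair $x=(Q,w)$, where $w$ is a variable of $J_i$ and $Q$ is a closed binary relation with $D_w\subseteq\ran Q$. A solution $\varphi\in S_i$ \emph{fits} $a$ at $x$ if $(a,\varphi(w))\in Q$. These solutions form a convex subset of $S_i$. The value $a$ is \emph{alive} at $x$ if there is such a solution, and \emph{dead} otherwise.

A walk $\pi$ from $(Q,w)$ to $(Q',w')$ is a walk from $w$ to $w'$ whose relation $R_\pi$ is composed with $Q$ on the left and with $Q'^{-1}$ on the right. For every walk we write $[\pi]=\langle R_\pi\rangle$. Members of $S_i$ respect the lists. So if one of them fits $a$ at $x$ and $b$ at $y$, then $(a,b)\in R_\pi$ for every walk $\pi$ from $x$ to $y$ in $J_i$.

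We prove the following statements about ports and walks in $J_i$, by downward induction on $i$.
\begin{enumerate}[(a)]
\item If $a$ is alive at $x$ and $b$ is alive at $y$, but no solution fits both, then $(a,b)\notin[\pi]$ for some walk $\pi$ from $x$ to $y$.
\item If $b\in\dom Q$ is dead at $x=(Q,w)$, then $(b,b)\notin[\pi]$ for some walk $\pi$ from $x$ to $x$.
\item If, in addition, $b$ is between two values $p,q$ that are alive at $x$, then $[\pi]$ misses $\{p,b\}\times\{b,q\}$ for some walk $\pi$ from $x$ to $x$.
\end{enumerate}
The theorem follows from (a), (b) and the Helly property in $S_1$, using the ports $(\Delta_D,v)$. For $i=n+1$ there are no ports. Assume the statements for $J_{i+1}$, and put
\[
e=v_i,\qquad L=L_e(J),\qquad \eta=\eta_e,\qquad M=\langle L\cup\{\eta\}\rangle\subseteq D_e.
\]
Each constraint $Q(e,w)$ of $J_i$ gives a port $(Q,w)$ of $J_{i+1}$, which we call an \emph{edge port}.

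Below, $\sigma$ and $\sigma'$ range over walks from $e$ to $e$ in $J_i$, including the walk of length zero. We have $\Delta_L\subseteq[\sigma]\subseteq M^2$ and $[\sigma\sigma']\subseteq[\sigma]\circ[\sigma']$. Call $\sigma$ \emph{open on the left} if $\eta\in\dom R_\sigma$. In that case $\dom[\sigma]=M$, and otherwise $\dom[\sigma]=L$. Define \emph{open on the right} symmetrically. Call $\sigma$ \emph{open} if it is open on both sides, and \emph{half-open} if it is open on the right only. Appending an open walk preserves each of these two properties.

\begin{claim}\label{cl:hub}
Let $C$ be a nonempty convex subset of $M$ that is disjoint from $L$, and suppose that $[\sigma]$ meets $C\times C$ for every open $\sigma$. Then some $\sigma$ is not open.

Suppose further that $F,F'$ are convex subsets of $M$, both meeting $L$, such that
\begin{enumerate}[(i)]
\item every convex subset of $M$ that meets $F$ and $F'$ also meets $C$, and
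\item no map tight for $(F\cap L,F'\cap L)$ sends an element of $C$ into $L$.
\end{enumerate}
Then $[\sigma]$ misses $(F\cup C)\times(C\cup F')$ for some $\sigma$.
\end{claim}

\begin{claimproof}
Suppose that the first or the second conclusion fails. In the first case all walks are open, and all statements below involving $F$ or $F'$ are to be ignored. In the second case put $F_0=F\cap L$ and $F_1=F'\cap L$.

If $\sigma$ is open on neither side, then $[\sigma]$ meets $F_0\times F_1$. If $\sigma$ is half-open, then $[\sigma](F_0)$ is convex in $M$, contains $F_0$, and meets $C\cup F'$. By (i) it meets $C$. Considering $\sigma^{-1}$ shows that $[\sigma](F_1)$ meets $C$ as well.

Take the convex sets $[\sigma](C)$ for open $\sigma$, and $[\sigma](F_0)$ and $[\sigma](F_1)$ for half-open $\sigma$. Two such sets $[\sigma](A)$ and $[\sigma'](A')$ intersect if $[\sigma\sigma'^{-1}]$ meets $A\times A'$. This holds by hypothesis if $A=A'=C$, by reflexivity on $L$ if $A=A'=F_j$, and by the previous paragraph otherwise. So their intersection $B_0\subseteq C$ is nonempty. By Lemma~\ref{lem:convex}(3), $[\sigma](B_0)\supseteq B_0$ for all open $\sigma$. Let $B\subseteq B_0$ be a minimal nonempty convex set with $[\sigma](B)\supseteq B$ for all open $\sigma$.

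We show that every convex set $A$ that meets both $L$ and $B$ contains $B$. Fix $\lambda\in L$, and let $B'$ be the intersection of $B$ with all convex sets $A$ that contain $\lambda$ and meet $B$. It is nonempty by the Helly property. For open $\sigma$ and such a set $A$, the set $[\sigma](A)$ is convex and contains $\lambda$. It also meets $B$, because $[\sigma^{-1}](B)\supseteq B$. Lemma~\ref{lem:convex}(3) now gives $[\sigma](B')\supseteq B'$. Hence $B'=B$.

Fix $b\in B$ and let $\sigma$ be open. If $(\eta,\eta)\in R_\sigma$, then $(b,b)\in[\sigma]$. Otherwise $\eta$ has a successor in $L$, and hence so does every element of $M$. Then the convex set $[\sigma](b)$ meets both $L$ and $B$, and again $(b,b)\in[\sigma]$.

For any $b'\in M\setminus L$, no member of $S_{i+1}$ fits $b'$ at all edge ports. By the Helly property,
\begin{equation}\label{eq:conflict}
\text{$b'$ is dead at an edge port, or is alive at two edge ports with no solution fitting both.}
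\end{equation}
Also, a walk $\pi$ between edge ports in $J_{i+1}$ gives a walk $\sigma$ with $[\sigma]\subseteq[\pi]$. If all walks are open, then (a) and (b) for $J_{i+1}$ contradict~\eqref{eq:conflict} for $b'=b$.

In the second case, our choice of $b$ ensures that every $[\sigma]$ meets $(F_0\cup\{b\})\times(\{b\}\cup F_1)$. Apply Lemma~\ref{lem:between}(1) to obtain $p,q\in L$ and $b'=h(b)$ between them. Every $[\sigma]$ meets $\{p,b'\}\times\{b',q\}$, and $b'\notin L$ by (ii). The first alternative of~\eqref{eq:conflict} contradicts (c). In the second, (a) gives $\pi$ with $(b',b')\notin[\pi]$ and $b'\in\dom[\pi]\cap\ran[\pi]$. This contradicts Lemma~\ref{lem:between}(3).
\end{claimproof}

We next connect ports of $J_i$ to $e$. For a port $x=(Q,e)$, let $P^*=Q$. For any other port $x$, let $P^*=[\pi]$, where $\pi$ is any walk in $J_{i+1}$ from $x$ to an edge port. In both cases $L\subseteq\ran P^*$. Put $P=P^*\cap(D\times M)$ if $\eta\in\ran P^*$, and $P=P^*\cap(D\times L)$ otherwise. We call $P$ an \emph{approach} from $x$, and $P(a)$ a \emph{cell} of $a$ at $x$. The range of $P$ is $M$ or $L$, and its cells are convex in this range. For approaches $P$ from $x$ and $P'$ from $y$, and for every $\sigma$,
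\begin{equation}\label{eq:contains}
P\circ[\sigma]\circ P'^{-1}\supseteq[\pi]\quad\text{for some walk $\pi$ from $x$ to $y$ in $J_i$.}
\end{equation}

\begin{claim}\label{cl:pair}
If two cells $F,F'$ meet $L$, and every $[\sigma]$ meets $F\times F'$, then $F\cap F'\cap L\ne\emptyset$.
\end{claim}
\begin{claimproof}
The walk of length zero shows that $C=F\cap F'$ is nonempty. Suppose that $C\cap L=\emptyset$. Then $F$ and $F'$ are convex in $M$. For open $\sigma$, consider the four convex subsets of $[\sigma]$ that restrict one coordinate to $F$ or to $F'$. They intersect pairwise, so $[\sigma]$ meets $C\times C$. Condition (i) of Claim~\ref{cl:hub} is the Helly property, and (ii) holds because tight maps preserve $F$ and $F'$. That claim gives a contradiction.
\end{claimproof}

\begin{claim}\label{cl:glue}
Consider values $a$ at $x$ and $b$ at $y$. Suppose that some member of $S_{i+1}$ fits those of the two whose port is not at $e$. If $\lambda\in L$ lies in all cells of $a$ and of $b$, then some member of $S_i$ fits both.
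\end{claim}
\begin{claimproof}
Set $e=\lambda$, which takes care of ports at $e$. We need a member of $S_{i+1}$ that fits the remaining values and fits $\lambda$ at every edge port. Any two of these requirements can be met. For two edge ports this holds because $\lambda\in L$. For one edge port and $x$ or $y$ it follows from (a) for $J_{i+1}$. For $x$ and $y$ it is assumed. Now use the Helly property.
\end{claimproof}

\smallskip\noindent\emph{Proof of (a).}
By induction we may assume the first hypothesis of Claim~\ref{cl:glue}. So the cells of $a$ and $b$ have no common element in $L$. Since $a$ is alive, its own cells have one, and the same holds for $b$. Hence $P(a)\cap P'(b)\cap L=\emptyset$ for some approaches $P,P'$. Claim~\ref{cl:pair} and~\eqref{eq:contains} give the required walk.

\smallskip\noindent\emph{Proof of (b) and (c).}
By induction we may assume that $x$ is at $e$, or that $b$ is alive at $x$ in $J_{i+1}$. Thus $b\in\dom P^*$ for every approach $P$ from $x$. Suppose that the conclusion of (b), or of (c), fails. Let $\rho=P\circ[\sigma]\circ P'^{-1}$ for approaches $P,P'$ from $x$. By~\eqref{eq:contains}, in case (b) we always have $(b,b)\in\rho$. In case (c), both $\rho$ and $\rho^{-1}$ meet $\{p,b\}\times\{b,q\}$. By Lemma~\ref{lem:between}(3), in either case
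\begin{equation}\label{eq:loop}
(b,b)\in\rho\quad\text{whenever } b\in\dom\rho\cap\ran\rho.
\end{equation}

We show that every cell $C=P(b)$ meets $L$. First, $C\ne\emptyset$. This is clear in case (b). In case (c), take $P'=P$ and $\sigma$ of length zero. Either $b\in\dom P$, or there is $c\in P(p)\cap P(q)$. In the latter case apply $\tau$ to some $(b,c')\in P^*$, $(p,c)$ and $(q,c)$ to get $c\in C$.

Suppose that $C\cap L=\emptyset$. Then $\ran P=M$, and by~\eqref{eq:loop} every open $\sigma$ has $[\sigma]\cap C^2\neq\emptyset$. If $\sigma$ is not open, then $[\sigma]$ misses $C^2$. In case (b) all walks must therefore be open, contradicting Claim~\ref{cl:hub}.

In case (c) put $F=P(p)$ and $F'=P(q)$. A convex set containing $a\in F$ and $a'\in F'$ contains $\tau(c,a,a')\in C$ for every $c\in C$. This proves (i). For (ii), let $h$ be tight for $(F\cap L,F'\cap L)$, and obtain $\bar h$ by replacing its constants by $p$ and $q$. Then $h(C)\subseteq P(\bar h(b))$. Some tight map returns $\bar h(b)$ to $b$. Replacing its constants by members of $F\cap L$ and $F'\cap L$ gives $h'$ with $h'h(C)\subseteq C$. As $h'$ preserves $L$, the set $h(C)$ misses $L$. Now Claim~\ref{cl:hub} gives $\sigma$ such that $P\circ[\sigma]\circ P^{-1}$ misses $\{p,b\}\times\{b,q\}$, a contradiction.

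So all cells of $b$ meet $L$, and~\eqref{eq:loop} applies to every $\rho$. By Claim~\ref{cl:pair} and the Helly property, the cells have a common element in $L$. By Claim~\ref{cl:glue}, $b$ is alive. This contradiction completes the induction.
\end{proof}

\section{Rails}\label{sec:rails}

This section gives a variant of directed flow augmentation~\cite{fa1}. We need it to respect a prescribed node set $X$ on both sides of the cut. We also need certain walks that use only arcs of the original digraph.

Let $G$ be a digraph with nodes $s$ and $t$. A \emph{rail system} is a family of pairwise disjoint sequences of distinct arcs, called \emph{rails}. Let $A$ be the set of all rail arcs. The \emph{exits} are $s$ and the heads of rail arcs. The \emph{entries} are $t$ and the tails of rail arcs. We index both by their arcs.

A \emph{pointer vector} $z$ chooses one position $z_l$ on each rail $l$, and $A_z$ is the set of chosen arcs. An exit is \emph{early} if it is $s$ or its arc lies strictly before the pointer. An entry is \emph{late} if it is $t$ or its arc lies strictly after the pointer. We call $z$ \emph{blocking} if $G-A$ has no path from an early exit to a late entry. Then $G-A_z$ has no such path either, as we see by splitting a path at its rail arcs. In particular, $A_z$ separates $s$ from $t$.

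An \emph{out-fork} for an interval of a rail is a node, its \emph{apex}, together with a walk from the apex to the tail of each arc in the interval. An \emph{in-fork} has walks from the heads to the apex.

\begin{lemma}\label{lem:rails}
Given $G,s,t$ and $K$, we can list rail systems with at most $K$ rails in time fpt in $K$, so that the following holds. For any pairwise disjoint intervals of one rail of a listed system, we can compute out-forks and in-forks in polynomial time, with each arc of $G$ used by at most $2^{K+3}$ forks of each kind.

Moreover, for every node set $X$ with $s\in X$, $t\notin X$ and $|\delta(X)|\le K$, some listed system is \emph{correct for $X$}. This means that it has a blocking pointer vector such that
\begin{enumerate}[(1)]
\item on each rail, the arcs before the pointer have both ends in $X$, the chosen arc is in $\delta(X)$, and the arcs after it have both ends outside $X$;
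\item the computed out-fork of an interval before the pointer has its apex in $X$, and the computed in-fork of an interval after the pointer has its apex outside $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
We add rails one at a time, starting with none, and list all systems encountered. We describe the choices that preserve (1) for a fixed $X$; the algorithm tries all choices. Each rail contains a different arc of $\delta(X)$, so it suffices to show that we can continue whenever the pointer vector is not blocking.

\smallskip\noindent\emph{Corners.}
Suppose that $G-A$ has a path from an early exit of $l$ to a late entry of $l'$. Here $l$ is a rail or the single exit $s$, and $l'$ is a rail or the single entry $t$. Consider the index pairs $(a,b)$ such that $G-A$ has a path from exit $a$ of $l$ to entry $b$ of $l'$. Such a pair is a \emph{corner} if there is no other such pair $(a',b')$ with $a'\le a$ and $b'\ge b$.

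The corners can be listed so that both coordinates strictly increase. Choose a path for each. These paths are vertex-disjoint, since otherwise the exit of an earlier corner would reach the entry of a later one. Some corner has an early exit and a late entry; fix one and call it \emph{active}. An earlier corner path starts in $X$, so it lies in $X$ unless it meets $\delta(X)$. A later corner path ends outside $X$, so it lies outside $X$ unless it meets $\delta(X)$.

\smallskip\noindent\emph{The pointer.}
Let $x_0,\dots,x_n$ be the active path. Give a node the score $1$ if it is in $X$, and $-1$ otherwise. Choose $i$ to maximize the total score of $x_0,\dots,x_i$. Then $x_ix_{i+1}\in\delta(X)$, and this will be the chosen arc. Give the arc $x_jx_{j+1}$ the position $j$.

Let $x_a,\dots,x_b$ be a maximal run of nodes in $X$ with $a>i$, and put $d=a-1-i\ge1$. By the choice of $i$, the run has at most $d$ nodes. So the arcs touching it have positions in $[i+d,i+2d]$. Symmetrically, for each maximal run outside $X$ before $x_i$, the arcs touching it have positions in $[i-2d,i-d]$ for some $d\ge1$.

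\smallskip\noindent\emph{Filtering.}
For each such run choose a power of two $h$ with $h\le d<2h$. On all corner paths, keep only the positions $j$ with $\lfloor j/h\rfloor\equiv\lfloor i/h\rfloor\pmod5$. This keeps the chosen arc and discards the arcs touching the run. The same kind of filter, applied to corner numbers, keeps the active corner and discards any given other corner. We use it for each other corner whose path meets $\delta(X)$.

At most $K$ filters are needed in total, and each is specified by one of $O(\log|G|)$ choices. The surviving arcs, ordered by corner and then by position, form the new rail. It satisfies (1). Altogether we list $(O(\log|G|))^{K^2}K^{O(K)}$ systems, which is at most $f(K)|G|$ for a computable $f$.

\smallskip\noindent\emph{Forks.}
We construct out-forks by induction over the rails; in-forks are symmetric. If an interval lies in one corner path, its apex is the tail of its first arc and the walks follow that path. Otherwise the exits of its corners span an interval of the older rail $l$. Take an out-fork for that interval, and extend its walks through the arcs of these exits and along the corner paths. If our interval lies before the pointer, its corners are no later than the active one. Their exits are then early, so (2) follows by induction.

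Among the intervals of $l$ arising in this way, only consecutive ones can overlap. We apply the induction separately to the odd-numbered and the even-numbered ones. In the newly added parts, an arc is used by at most two forks as an exit arc, and by at most three as an arc of a corner path. A bound $c$ for $l$ thus gives the bound $2c+5$ for the new rail. It never exceeds $2^{K+3}$.
\end{proof}

\section{Algorithm for Selective Languages}\label{sec:algorithm}

Throughout this section, $\Gamma$ has a majority polymorphism $m$ and is selective. Selectivity is used only in Section~\ref{ssec:grids}.

\subsection{Iterative Compression and the Cut Problem}

By iterative compression~\cite{rsv}, we may assume that we know at most $k+1$ constraints whose removal leaves a satisfiable instance. We guess the values of their variables, remove these constraints, and charge the violated ones to both budgets. We are left with a satisfiable instance and a bounded set $\Pi$ of pins.

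Give each constraint $e=R(x_1,x_2,\dots)$ its own variables $u_{e,1},u_{e,2},\dots$, joined to the old ones by undeletable equalities $u_{e,i}=x_i$. Replace $e$ by its unary and binary projections. These projections and the undeletable equalities are called \emph{pieces}. With the trivial projections of the equalities, they form a satisfiable binary instance $I$. The word \emph{constraint} now refers to the original, deletable constraints, and deleting one deletes all its pieces.

A \emph{witness} is an assignment that satisfies the undeletable equalities and $\Pi$, and violates at most $k$ constraints. It is \emph{minimal} if no witness violates a proper subset of the pieces it violates. We seek a witness of minimum cost, and may take it to be minimal.

Fix an order of the variables, and write $L_v=L_v(I)$. Let $\eta$ assign a value to each variable. The digraph $G_\eta$ has nodes $s$, $t$, and $(v,B)$ for all variables $v$ and all $B\subseteq D$. Its arcs are as follows.
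\begin{itemize}
\item There is a \emph{list arc} $(v,B)\to(v,B')$ whenever $B\cap(L_v\cup\{\eta(v)\})\subseteq B'$.
\item Each undeletable equality $u=x$ gives arcs $(u,B)\to(x,B)$ and $(x,B)\to(u,B)$.
\item Let $e$ be a constraint with relation $R$, and put $R_{ij}=\{(\bt[i],\bt[j]):\bt\in R\}$. For all $i,j$ and $B$, the constraint $e$ \emph{owns} an arc $(u_{e,i},B)\to(u_{e,j},R_{ij}(B))$ with \emph{label} $(R,i,j,B)$. We allow $i=j$.
\item Each pin $(v,a)$ gives arcs $s\to(v,\{a\})$ and $(v,D\setminus\{a\})\to t$.
\end{itemize}

For a witness $\beta$, let $X_\beta=\{s\}\cup\{(v,B):\beta(v)\in B\}$. Call $v$ \emph{exceptional} if $\beta(v)\notin L_v$. We say that $\eta$ \emph{suits} $\beta$ if they agree on all exceptional variables. In that case every arc of $\delta(X_\beta)$ comes from a piece that $\beta$ violates. Hence
\[
|\delta(X_\beta)|\le K:=kr^22^{|D|}.
\]

\begin{lemma}\label{lem:sound}
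Let $J$ be obtained from $I$ by restricting to a suffix of the order and deleting constraints. If no solution of $J$ respects a given set of pins, then for two of these pins $(u,a),(v,b)$, possibly equal, $G_\eta$ has a path from $(u,\{a\})$ to $(v,D\setminus\{b\})$ that uses only list arcs and arcs of pieces of $J$.
\end{lemma}
\begin{proof}
We have $L_v\subseteq L_v(J)$. Apply Theorem~\ref{thm:walk}, adding $\eta(v)$ to the list of $v$ if it satisfies the unary pieces of $J$. Follow the resulting walk in $G_\eta$, starting from $(u,\{a\})$. At each visit, intersect the current set with the list and with all unary pieces of $J$. The final set omits $b$, and a list arc leads to $(v,D\setminus\{b\})$.
\end{proof}

Thus, for every $\eta$, if a set of owned arcs separates $s$ from $t$, then deleting their owners leaves an instance with a solution that respects $\Pi$.

\subsection{Ordering the Variables}

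\begin{lemma}\label{lem:order}
There is a bounded $N$ for which we can find, in fpt time, an order such that every witness has fewer than $N$ exceptional variables.
\end{lemma}

\begin{proof}
We use local search with the potential $\Phi=\sum_v|L_v|$, which is at most linear in the input size. It suffices to increase $\Phi$ in fpt time whenever some witness $\beta$ has at least $N$ exceptional variables.

Guess a suffix $U$ of the order that contains exactly $N$ of them. Using a perfect hash family~\cite{ayz}, guess $\eta$ agreeing with $\beta$ on these $N$ variables. Let $G$ and $X$ be the restrictions of $G_\eta$ and $X_\beta$ to the nodes $(v,B)$ with $v\in U$. Then $\delta(X)$ consists of at most $K$ owned arcs. For an exceptional $v\in U$, put
\[
a_v=(v,\{\eta(v)\})\in X,\qquad b_v=(v,D\setminus\{\eta(v)\})\notin X.
\]

Let $N'=rK(|D|+1)+1$. Suppose that we find at most $K$ owned arcs separating $a_v$ from $b_v$ in $G$, for $N'$ exceptional variables $v$. Move the at most $rK$ variables of their owners to the front of the order. The lists of the other variables do not shrink. By Lemma~\ref{lem:sound} with the single pin $(v,\eta(v))$, at least $N'-rK$ of them grow. The moved variables lose at most $rK|D|$ values, so $\Phi$ increases.

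It remains to find such arcs. Classify each exceptional $v\in U$ by two sets: the arcs of $\delta(X)$ whose tails are reachable from $a_v$, and those whose heads reach $b_v$, both in $G-\delta(X)$. Some class $V$ has at least $N/4^K$ members. Guess $v_0\in V$. Apply Lemma~\ref{lem:rails} with source $a_{v_0}$ and sink $b_{v_0}$, and guess a system that is correct for $X$. Let $z$ be its unknown pointer vector.

Let $v\in V$. A path from $a_v$ to a node outside $X$ can be rerouted, before its first arc of $\delta(X)$, to start at $a_{v_0}$. The new part avoids $\delta(X)$. The symmetric statement holds for paths from $X$ to $b_v$. Since $z$ is blocking, it follows that in $G-A_z$ the node $a_v$ reaches neither a late entry nor $b_v$, and no early exit reaches $b_v$.

For each rail $l$, let $\alpha_l(v)$ be the last position whose tail is reachable from $a_v$ in $G-A$, or the first position if there is none. Let $\gamma_l(v)$ be the first position whose head reaches $b_v$ in $G-A$, or the last position if there is none. We have shown that $\alpha_l(v)\le z_l\le\gamma_l(v)$.

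If $N$ is large enough, repeated use of the Erd\H{o}s--Szekeres theorem gives a sequence of $N'$ members of $V$ along which each of these at most $2K$ functions is monotone. Guess only its first and last members $v'$ and $v''$. Let $S$ consist of the tails at positions up to $\max(\alpha_l(v'),\alpha_l(v''))$ on each rail $l$. Let $T$ consist of the heads at positions from $\min(\gamma_l(v'),\gamma_l(v''))$ onwards. Then $S\subseteq X$ and $T\cap X=\emptyset$. So a minimum cut computation finds at most $K$ owned arcs separating $S$ from $T$.

For each $v$ in the sequence, every path from $a_v$ to $b_v$ contains a rail arc. The tail of the first such arc is in $S$, and the head of the last is in $T$. Hence our cut separates all $N'$ pairs. The algorithm tries all guesses and tests whether $\Phi$ increases.
\end{proof}

We fix this order. By perfect hashing, we can list maps $\eta$ in fpt time so that every witness is suited by one of them.

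\subsection{Removing Grids}\label{ssec:grids}

Fix $\eta$ and a system listed by Lemma~\ref{lem:rails} for $G_\eta$. Fix two rails and a label for each, both labels having the same relation $R$. A \emph{grid} is an array of distinct constraints, called \emph{points}, each owning an arc with the given label on each of the two rails. We require that points in higher rows come earlier on the first rail, and points in columns further left come earlier on the second.

\begin{lemma}\label{lem:grid}
There is a bounded $g$ such that, given a $g\times g$ grid, we can find in fpt time a point $e$ with the following property. If $\beta$ is a minimal witness suited by $\eta$, and the system is correct for $X_\beta$, then the two pointers are not both at these arcs of $e$.
\end{lemma}

\begin{proof}
We shrink the grid twice without knowing $\beta$, and return the centre of the result. Assuming that $\beta$ exists, we then shrink it once more and contradict selectivity. Each stage uses the product Ramsey theorem with a bounded number of colours that is independent of $g$. So we can choose $g$ to make every grid below as large as needed.

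\smallskip\noindent\emph{Types.}
A \emph{step} is a triple $(u,\rho,v)$ of one of three kinds: a binary piece in either direction; $(v,\Delta_B,v)$ for a unary piece $B$ on $v$; or $(v,\Delta_B,v)$ for an invariant set $B\supseteq L_v$. The \emph{type} of a walk made of steps is the composition of their relations. Types are invariant. Given $\beta$, a step is \emph{valid} if $(\beta(u),\beta(v))\in\rho$, and a walk is valid if all its steps are. By Lemma~\ref{lem:order}, the number of invalid steps is bounded.

We regard each arc of $G_\eta$ as a step, reading a list arc at $v$ as $(v,\Delta_{L_v},v)$. Arcs at $s$ or $t$ count as invalid and have type $D^2$. If a valid walk in $G_\eta$ from $(u,B)$ to $(v,B')$ has type $\rho$, then $\rho(B)\subseteq B'$.

Let $\cT$ be the digraph with nodes $(v,\rho)$ for $\rho\subseteq D^2$, and arcs $(u,\rho)\to(v,\rho\circ\rho_0)$ for each step $(u,\rho_0,v)$. Let $\cT^+$ be the analogous digraph on triples $(v,\rho,\rho')$, in which a step is composed with both relations. Choose a bounded $K_1$ that exceeds the number of invalid arcs in each of $G_\eta$, $\cT$ and $\cT^+$, for every witness.

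\smallskip\noindent\emph{First stage.}
Compute both forks for the intervals spanned by the rows on the first rail, and for those spanned by the columns on the second. Each point has four fork walks. Pass to a subgrid in which their types do not depend on the point.

For a coordinate $i$ of $R$, a relation $\rho$ and a set $T$ of points, consider two families of paths in $\cT$. Both end in $\{(u_{p,i},\rho):p\in T\}$. The \emph{inner} paths start in $\{(u_{p,i},\Delta_D):p\in T\}$. The \emph{outer} paths start at any node $(v,\Delta_D)$. A family is \emph{thin} if some set of at most $K_1$ arcs meets all its paths. By Menger's theorem, a family that is not thin for $T$ is not thin for some subset of at most $s_0=2K_1+2$ points.

Colour the $s_0\times s_0$ subgrids by which families are thin. We obtain a grid in which each family is either thin for the whole grid, or thin for no $s_0\times s_0$ subgrid. For each thin family choose a set of at most $K_1$ arcs meeting it. Call a variable an \emph{anchor} if it is pinned or occurs in the head of a chosen arc. There are boundedly many anchors. Delete the rows containing a point that has an anchor among its variables.

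\smallskip\noindent\emph{Second stage.}
Let $h=(K_1+1)4^{K_1+1}+1$. A \emph{line} is a sequence of points that moves strictly downwards, and either strictly to the right or strictly to the left. A \emph{frame} is a line of $2h$ points that moves to the right. Its \emph{interior} consists of the points strictly between its two middle points in both row and column.

We make the following definitions for every coordinate $i$, anchor $w$ and relation $\rho$. Root $\cT$ at $(w,\Delta_D)$, and identify a point $p$ with the node $(u_{p,i},\rho)$. For a frame $F$, let $S(F)$ be the union of the sets of nodes left reachable by the cuts of size at most $K_1$ between the root and $F$. By Proposition~\ref{prop:important}, we can compute $S(F)$, and at most $K_14^{K_1}$ arcs leave it. Number these arcs. Consider the following questions.
\begin{enumerate}[(Q1)]
\item Given a line of $2h+1$ points, can at most $K_1$ arcs of $\cT$ separate the root from the $2h$ other points but not from the middle one?
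\item Take a frame $F$, a number $\iota$, a relation $\rho'$ and a line of $2h+1$ points in the interior of $F$. Let $x$ be the head of the $\iota$th arc leaving $S(F)$; the answer is no if this arc does not exist. Ask (Q1) in the part of $\cT^+$ whose first two components lie outside $S(F)$, with root $(x,\Delta_D)$ and with $p$ identified with $(u_{p,i},\rho,\rho')$.
\item Given frames $F,F'$, points $p,p'$ and a relation $\rho'$, does some node of $\cT$ have walks of type $\rho'$ to both $p$ and $p'$ that stay within $S(F')\setminus S(F)$?
\item Given a frame $F$, is $S(F)$ empty?
\end{enumerate}
All can be answered in fpt time, using Proposition~\ref{prop:important}. Pass to a subgrid in which, for each choice of the other parameters, the answers depend only on the relative order of the rows and columns involved.

Now all answers to (Q1) and (Q2) are negative. Otherwise take a line of $3h$ points in the same direction, inside one frame in the case of (Q2). Each of its middle $h$ points is the middle of a subline of $2h+1$ points containing the other $h-1$. This contradicts Lemma~\ref{lem:anti}.

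We return the centre $e$ of this grid.

\smallskip\noindent\emph{The witness.}
Suppose that $\beta$ contradicts the lemma. Shrink the four open quadrants around $e$ in turn, so that $\beta$ gives the same tuple $\bt_q$ to all points of quadrant $q\in\{1,2,3,4\}$. As each quadrant has more than $k$ points, $\bt_q\in R$. The \emph{halves} are upper $\{1,2\}$ and lower $\{3,4\}$, which belong to the \emph{row direction}, and left $\{1,3\}$ and right $\{2,4\}$, which belong to the \emph{column direction}.

Let $H$ be a half. An \emph{$H$-set at $i$} is a set $\rho(a)$, where $\rho$ is an invariant binary relation and $a,a'\in D$ satisfy
\[
\bt_q[i]\in\rho(a)\ \text{ for }q\in H,\qquad \bt_q[i]\in\rho(a')\ \text{ for }q\notin H.
\]
Selectors are idempotent. So if $Y$ is an $H$-set at $i$, and a polymorphism $f$ is a selector for the direction of $H$, then
\begin{equation}\label{eq:selector}
f(\bt_1[i],\dots,\bt_4[i],c)\in Y\quad\text{for every }c\in Y.
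\end{equation}
A direction \emph{splits} $i$ if its two halves have disjoint sets at $i$.

\begin{claim}\label{cl:one}
No coordinate is split by both directions.
\end{claim}
\begin{claimproof}
Suppose that $i$ is, and put $y_q=\bt_q[i]$. By~\eqref{eq:selector}, $f(y_1,\dots,y_4,y_1)\ne f(y_1,\dots,y_4,y_4)$ for every polymorphism $f$ that is a selector. This contradicts selectivity for the equality relation.
\end{claimproof}

\begin{claim}\label{cl:rail}
Let $(R,i,j,B)$ be the label of the first rail. There are an upper set $Y$ at $i$ and a lower set $Y'$ at $j$ with $R_{ij}\cap(Y\times Y')=\emptyset$. The row direction splits both $i$ and $j$. The same holds for the second rail, with left and right sets and the column direction.
\end{claim}
\begin{claimproof}
At most $2^{K+3}K_1$ rows have an out-fork with an invalid arc. Choose one row above $e$ and one below $e$ whose out-forks are valid. Let $\rho$ be the common type of the fork walks, and let $a,a'$ be the values that $\beta$ gives to the variables of the two apexes. These show that $Y=\rho(a)$ is an upper set at $i$. The upper apex lies in $X_\beta$, so $Y\subseteq B$.

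In the same way, the inverse type of the in-forks gives a lower set $Y'$ at $j$. The lower apex lies outside $X_\beta$, so $Y'$ misses $R_{ij}(B)$. Finally, $R_{ij}(Y)$ is an upper set at $j$ disjoint from $Y'$, and $R_{ij}^{-1}(Y')$ is a lower set at $i$ disjoint from $Y$.
\end{claimproof}

When $i=j$ we also need the two sets to intersect. This is where we use the minimality of $\beta$ and the remaining preparations.

\begin{claim}\label{cl:unary}
If $i=j$ in Claim~\ref{cl:rail}, then $Y$ and $Y'$ can be chosen to have a common element.
\end{claim}
\begin{claimproof}
Put $u=u_{e,i}$, $y_q=\bt_q[i]$ and $R_i=\dom R_{ii}$. The arc of $e$ leaves $X_\beta$, so $\beta(u)\notin R_i$.

A \emph{loop} is a valid walk from $u$ to $u$ that visits no anchor. A \emph{ray} is a valid walk from an anchor to $u$ that visits no anchor after its start. Let $E$ be the set of values $c$ such that $(c,c)\in\rho$ for every loop type $\rho$, and $c\in\ran\rho$ for every ray type $\rho$. It is invariant and contains $\beta(u)$.

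It also contains every $y_q$. Indeed, a loop of type $\rho$ uses no arc chosen in the first stage, so the inner family for $\rho$ is not thin. It is then not thin within quadrant $q$, so one of its paths there is valid. Thus $(y_q,y_q)\in\rho$. For a ray, the outer family gives $y_q\in\ran\rho$ in the same way.

For a ray of type $\rho$ from $w$, call $\rho(\beta(w))\cap E$ its \emph{target set}. Target sets are convex in $E$. We show that they have no common element $c\in E\cap R_i$. Let $J$ consist of the pieces satisfied by $\beta$. Each $L_v(J)$ is invariant and contains $L_v$ and $\beta(v)$. So a walk in $J$ with these lists is a valid walk of steps. If its ends are among the pins $\Pi\cup\{(u,c)\}$, we can realize it with the pinned values: give each visit to an anchor its value under $\beta$, and use the choice of $c$ for the parts that end at the pin on $u$. By Theorem~\ref{thm:walk} with no added values, $J$ has a solution respecting $\Pi$ and $(u,c)$. This solution also satisfies the piece $R_i$ on $u$, contradicting the minimality of $\beta$.

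Apply (Q1) to a line through $e$ in each direction, with the invalid arcs as the cut. This shows that every target set contains $y_1$ or $y_4$, and also $y_2$ or $y_3$. So it contains the values of some half. By the Helly property, two target sets are disjoint within $R_i$. Since all $y_q$ lie in $R_i$, these two sets belong to opposite halves, and neither contains a value of the other half.

We show that each of them contains a set at $i$ for its half, and that this set contains $\beta(u)$. By symmetry, consider a ray of type $\rho$ from $w$ such that $\rho(\beta(w))$ contains $y_1,y_3$ but neither $y_2$ nor $y_4$. We use the notation of the second stage for $i,w,\rho$.

Take a frame $F$ whose interior is a large square centred at $e$, and a translate $F'$ in the same rows lying wholly to its right. No valid walk leads from the root to $F'$. So $S(F')$ contains every node reachable from the root by a valid walk. By (Q4), $S(F)$ is nonempty and hence contains the root. By (Q1), it does not contain $e$. Let $x$ be the head of the last arc of our ray that leaves $S(F)$. Let $\rho'$ be the type of the rest of the ray, and let $a$ be the value of the variable of $x$ under $\beta$. Then
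\[
\beta(u)\in\rho'(a)\subseteq\rho(\beta(w)).
\]

Apply (Q2) to a line through $e$ in each direction. We get valid walks of type $\rho'$, avoiding $S(F)$, from $x$ to a point other than $e$ on each line. These points are reachable from the root by valid walks, so they lie in the left half. Thus one of them, $p$, is in quadrant $1$, and the other, $p'$, is in quadrant $3$. It follows that $y_1,y_3\in\rho'(a)$, and that (Q3) holds for $F,F',p,p',\rho'$.

Now take $2^{K_1}+1$ translates of $F$ side by side in the right half. For two of them, $F_1$ and $F_2$ from left to right, the sets $S(F_1)$ and $S(F_2)$ contain the same heads of invalid arcs. Every walk within $S(F_2)\setminus S(F_1)$ is therefore valid. Translate $p$ and $p'$ along with $F$ to $F_1$; they land in quadrants $2$ and $4$. The relative order is unchanged, so (Q3) holds for $F_1$, $F_2$ and these points. The node it provides gives a value $a'$ with $y_2,y_4\in\rho'(a')$. Hence $\rho'(a)\cap E$ is a left set at $i$, as required.

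We now have sets $Y,Y'$ at $i$ for two opposite halves, with $\beta(u)\in Y\cap Y'$ and $Y\cap Y'\cap R_i=\emptyset$. Intersecting them with $R_i$ shows that their direction splits $i$. By Claims~\ref{cl:one} and~\ref{cl:rail}, it is the direction of the rail under consideration.
\end{claimproof}

Each rail now has two sets $Y,Y'$. We choose a tuple $\bv$ that lies in all four sets at their respective coordinates. By Claims~\ref{cl:one} and~\ref{cl:rail}, the two labels have no coordinate in common, so we can treat the rails separately. If $i\ne j$, choose any $\bv[i]\in Y$ and $\bv[j]\in Y'$. If $i=j$, use Claim~\ref{cl:unary}.

By~\eqref{eq:selector}, a polymorphism that is a row selector sends $\bt_1,\dots,\bt_4,\bv$ to a tuple lying in both sets of the first rail. This tuple is not in $R$. The second rail excludes column selectors in the same way. This contradicts selectivity.
\end{proof}

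\subsection{Choosing the Pointers}

A matching between the positions of two rails is \emph{$g$-free} if no $g^2$ of its pairs can be arranged in a square that is read row by row on one rail and column by column on the other. This forbids one permutation pattern. The algorithm of Guillemot and Marx~\cite{gm} finds an occurrence of it, if there is one, in time fpt in $g$. The next proof adapts their merging technique; compare~\cite{hatzel,jlvw}.

\begin{lemma}\label{lem:dp}
Consider at most $q$ variables, each ranging over the positions of one of at most $q$ rails, with a cost in $\mathbb N\cup\{\infty\}$ for each value. There are at most $q$ conditions. Each is either $x\le y$ for two variables on the same rail, or membership of $(x,y)$ in a $g$-free matching between different rails. A cheapest solution can be found in time fpt in $q+g$.
\end{lemma}
\begin{proof}
Partition the rails into intervals, and call two parts \emph{adjacent} if some matching has a pair between them. Contracting intervals creates no forbidden pattern. By the Marcus--Tardos theorem~\cite{mt}, an $n\times n$ binary matrix avoiding a fixed permutation pattern has $O(n)$ ones. So a partition with $n$ parts has at most $cn$ adjacencies, for a computable $c=c(q,g)$.

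Start with singletons, which have degree at most $q$. While $n\ge2q$, there are at least $n/2$ pairs of consecutive parts, so some pair has degree sum at most $8c$. Merge it. When $n<2q$, merge arbitrarily until each rail is one part. Throughout, all degrees are at most $\max(8c,2q)$.

A \emph{placement} assigns parts to a subset of the variables. Its \emph{value} is the least cost of choosing positions in these parts that satisfy the conditions within the subset. Join two variables of a placement if their parts are equal or adjacent. A condition between different components is decided by the parts alone. So the value of a placement is either $\infty$ or the sum of the values of its components, and we can tell which.

By the degree bound there are at most $f(q,g)\,n$ connected placements, for a computable $f$. We maintain their values through the merges. Each new value is the minimum over at most $2^q$ placements in the previous partition. The final partition gives the optimum.
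\end{proof}

\subsection{Correctness Proof and Complexity Analysis}

\begin{theorem}\label{thm:algorithm}
If a core $\Gamma$ contains equality, has a majority polymorphism and is selective, then \wmin{\Gamma} has a deterministic fpt algorithm.
\end{theorem}
\begin{proof}
After compression, the algorithm proceeds as follows.
\begin{enumerate}
\item Order the variables by Lemma~\ref{lem:order}. Guess $\eta$ and a rail system for $G_\eta$.
\item Guess a label for each rail, and a partition of the rails into at most $k$ groups. All labels in a group must have the same relation. Allow each pointer only at arcs with the guessed label.
\item For every two rails in a group, form the matching of allowed positions whose arcs have the same owner. While it is not $g$-free, find a grid in it and remove the pair given by Lemma~\ref{lem:grid}.
\item Find a cheapest blocking pointer vector that respects all these matchings, where one rail in each group pays the weight of the owner of its chosen arc.
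\end{enumerate}
We return the cheapest set of owners found over all guesses.

Step 4 is an instance of Lemma~\ref{lem:dp}. The blocking conditions that involve $s$, $t$ or only one rail restrict at most one pointer. For distinct rails $l,l'$, the condition is $\phi(z_l)\le z_{l'}$. Here $\phi(a)$ is the last entry of $l'$ reachable in $G_\eta-A$ from an exit of $l$ before position $a$, or the first position if there is none. The function $\phi$ is nondecreasing. Take the pairs $(a,\phi(a))$ in which $a$ is the last position with its value of $\phi$. They form an increasing matching, which is $g$-free. The condition says that some pair $(x,y)$ of this matching has $z_l\le x$ and $y\le z_{l'}$. So we need $O(K^2)$ variables and conditions, and the whole algorithm runs in fpt time.

Every set returned has at most $k$ members, and by Lemma~\ref{lem:sound} its deletion leaves a solution that respects $\Pi$. Conversely, let $\beta$ be a minimal witness of minimum cost. In some branch, $\eta$ suits $\beta$, the system is correct for $X_\beta$, and the labels and groups describe its chosen arcs and their owners. All these owners are violated by $\beta$. By Lemma~\ref{lem:grid}, Step 3 keeps this pointer vector feasible. So Step 4 finds a set whose weight is at most the cost of $\beta$.
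\end{proof}

\section{Hardness Results}\label{sec:hardness}

Both reasons for hardness in Theorem~\ref{thm:main} lead to the same gadget. The reduction follows the idea of paired cuts~\cite{mr}, which also underlies the lower bounds in~\cite{fa3,lin}.

\subsection{Crossings}

\begin{definition}
A \emph{crossing} consists of $R\in\Gamma$, tuples $\bt_1,\dots,\bt_4\in R$, a tuple $\bv$, and invariant relations $T_1,T_2$ with two more coordinates than $R$. Each of these four additional coordinates has two designated values, $\on$ and $\off$. We require that
\begin{itemize}
\item $T_1$ contains $(\on,\off,\bt_1)$, $(\on,\off,\bt_2)$, $(\off,\on,\bt_3)$, $(\off,\on,\bt_4)$ and $(\on,\on,\bv)$;
\item $T_2$ contains the same tuples with $\bt_2$ and $\bt_3$ exchanged;
\item neither contains a tuple $(\on,\on,\bt)$ with $\bt\in R$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:crossing}
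If $\Gamma$ has no majority polymorphism or is not selective, then it has a crossing.
\end{lemma}
\begin{proof}
Suppose that there is no majority polymorphism. Restrict all idempotent ternary polymorphisms to the triples with a repeated entry. These restrictions form an invariant relation. It omits the tuple of majority values, although on any two coordinates this tuple agrees with one of the three projection operations. Project to a minimal set of coordinates on which the tuple is still omitted, and fix all but three of them to their majority values. We obtain an invariant relation $T$ that omits some $(a_1,a_2,a_3)$ and contains tuples $(b_1,a_2,a_3)$, $(a_1,b_2,a_3)$ and $(a_1,a_2,b_3)$. Take $R$ to be equality, $T_1=T_2=T\times\{a_3\}$, all $\bt_q=(a_3,a_3)$, and $\bv=(b_3,a_3)$. In coordinate $j\le2$, let $\on=a_j$ and $\off=b_j$. This is a crossing.

Now suppose that there is a majority polymorphism, and that $R,\bt_1,\dots,\bt_4,\bv$ violate selectivity. Consider the $5$-tuples $(a,a,b,b,a)$ and $(b,b,a,a,a)$ for $a,b\in D$. For each of them call $a$ its $\on$ value and $b$ its $\off$ value. Evaluate each idempotent $5$-ary polymorphism $f$ on all these tuples, and append $f(\bt_1,\dots,\bt_4,\bv)$. The results form an invariant relation $Q$.

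If all the former coordinates are $\on$, then $f$ is a row selector, so the appended tuple is not in $R$. Restrict $Q$ to the members whose appended tuple is in $R$, and project that tuple away. The result is preserved by the majority, so it has two coordinates that are never both $\on$. Taking for $f$ the first and the third projection shows that there is one of each form. Let $T_1$ be the projection of $Q$ to these two coordinates and the appended tuple. The five projection operations give the five required members. Column selectors give $T_2$ in the same way.
\end{proof}

\subsection{The Reduction}

We reduce from \textsc{Grid Tiling}, which is \Wone-hard with parameter $\kappa$~\cite[Chapter 14]{book}. Given sets $S_{ij}\subseteq\{1,\dots,n\}^2$ for $i,j\le\kappa$, it asks for $a_1,\dots,a_\kappa$ and $b_1,\dots,b_\kappa$ with $(a_i,b_j)\in S_{ij}$ for all $i,j$.

\begin{theorem}\label{thm:hard}
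If a core $\Gamma$ with equality has a crossing, then \wmin{\Gamma} is \Wone-hard, even with polynomially bounded weights.
\end{theorem}
\begin{proof}
A constraint of weight $W+1$ cannot be deleted; call it \emph{crisp}. Add one variable for each element of $D$, and impose every tuple of every relation of $\Gamma$ on these variables as a crisp constraint. Since $\Gamma$ is a core, every solution restricts to an automorphism on them, and we may compose it with the inverse. So we may use constants, and hence fixed invariant relations, as crisp constraints.

For each cell $(i,j)$ and each $p\in S_{ij}$, create a tuple $\bx_p$ of new variables and a constraint $R(\bx_p)$ of weight $1$. Each cell has two \emph{sides} $d\in\{1,2\}$. For side $d$, list the pairs of $S_{ij}$ in order of their $d$th coordinate. Insert \emph{dummy} positions so that no two pairs are consecutive. Among the dummies are \emph{markers} $0,\dots,n$. Marker $0$ is the first position, marker $n$ is the last, and the pairs with $d$th coordinate $a$ lie between markers $a-1$ and $a$. Each dummy has its own tuple of variables with a crisp constraint $R$.

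Let $\ell$ be the greatest length of these sequences, and put $\mu=\kappa^2+1$ and $B=(4\kappa^2+1)\ell+1$. For each position $\pi$ on side $d$, with tuple $\bx_\pi$, add variables $y_\pi,y'_\pi$ and the crisp constraint $T_d(y_\pi,y'_\pi,\bx_\pi)$. Fix $(y_\pi,y'_\pi)$ to $(\on,\off)$ at the first position and to $(\off,\on)$ at the last. Add the equalities
\[
y_\pi=y_{\pi+1}\ \text{ of weight }\mu(B-\pi),\qquad y'_{\pi-1}=y'_\pi\ \text{ of weight }\mu(B+\pi).
\]
For each marker, identify its $y$-variables on side $1$ across all cells with the same $i$. Do the same on side $2$ across all cells with the same $j$. Set $k=5\kappa^2$ and $W=4\kappa^2\mu B+\kappa^2$.

Suppose that there is a tiling. In each cell let $p$ be the chosen pair. On both sides, set $y$ to $\on$ up to and including the position of $p$, and set $y'$ to $\on$ from that position onwards. Set the remaining $y$ and $y'$ to $\off$. Give $\bx_p$ the value $\bv$. Give every other tuple a value $\bt_q$ that matches its positions relative to $p$. In each cell we delete $R(\bx_p)$ and four equalities, of total weight $4\mu B+1$. All other constraints hold.

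Conversely, consider a deletion set within both budgets and a solution of the rest. The values $\on$ and $\off$ of each coordinate differ, by the definition of a crossing. So each of the $4\kappa^2$ paths of equalities loses a constraint. By the choice of $B$, it loses exactly one. Thus on each side, $y$ is $\on$ exactly up to some position $\pi$, and $y'$ is $\on$ exactly from some position $\pi'$.

Every position in $[\pi',\pi]$ violates its constraint $R$, so none is a dummy. Hence $\pi\le\pi'$. The two deleted equalities weigh $2\mu B+\mu(\pi'-\pi)$. As $\mu>\kappa^2$, the weight budget forces $\pi=\pi'$ on every side. So each side selects a pair whose constraint is deleted. Only $\kappa^2$ deletions remain, so both sides of a cell select the same pair. The shared marker variables make these pairs a tiling.
\end{proof}

Theorem~\ref{thm:main} follows from Theorem~\ref{thm:algorithm}, Lemma~\ref{lem:crossing} and Theorem~\ref{thm:hard}, applied to the core.

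\section{Conclusions and Discussion}\label{sec:conclusions}

We have classified \textsc{Weighted MinCSP} for all finite-domain languages with equality. One gadget accounts for all hard cases, and one algorithm solves the others.

Two classification problems remain open. The first is to remove the equality assumption. The boundary must then change: \textsc{Weighted 3-Hitting Set} is in \FPT, although its language has no majority polymorphism. The second is the unweighted problem. Our algorithm applies to it, but our lower bound uses weights, and the two problems already differ on the Boolean domain~\cite{fa3}. Both questions lead to languages with near-unanimity polymorphisms of higher arity. An analogue of Theorem~\ref{thm:walk} for these languages would be a natural first step.

Finally, the Ramsey arguments make our dependence on $k$ very large. Can every tractable case of Theorem~\ref{thm:main} be solved in time $2^{k^{O(1)}}n^{O(1)}$?

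\end{document}
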